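\documentclass[12pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm}

\let\eps\varepsilon
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{conj}{Conjecture}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem*{techThm}{Theorem \ref{mainThm}, technical version}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}[section]

\begin{document}

\title{Uniform dimension growth in every degree, with applications to rational points near hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
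\maketitle

\begin{abstract}
In 2002, Heath-Brown conjectured that an irreducible projective variety of dimension $n$ and degree $d\geq 2$ has $O(B^{n+\eps})$ rational points of height at most $B$, with a constant independent of the coefficients of its equations. Salberger proved this for $d\geq 4$, which left the cubic case open. We prove the conjecture in every degree, with $B^\eps$ replaced by a power of $\log B$. This also answers a question of Serre.

The proof splits a real hypersurface according to the size of its second fundamental form and counts lattice points in rescaled prisms. It applies to points near a hypersurface as well. We extend Huang's upper bound from smooth hypersurfaces with nonzero Gaussian curvature to $C^2$ hypersurfaces with one nonzero principal curvature, and we obtain a bound for analytic hypersurfaces of each finite type that is sharp up to logarithms.
\end{abstract}

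\section{Introduction}
For a variety $X\subset\PP^m(\CC)$, let $\cN(X,B)$ be the number of points of $X$ that have integer homogeneous coordinates of magnitude at most $B$. A rational linear space of dimension $n$ has about $B^{n+1}$ such points. In \cite{HB}, Heath-Brown conjectured that all other irreducible varieties have far fewer.

\begin{conj}[Uniform dimension growth]\label{HBConj}
Let $X\subset\PP^m(\CC)$ be irreducible, of dimension $n\geq 1$ and degree $d\geq 2$. Then for each $\eps>0$ we have $\cN(X,B)\lesssim_{d,m,\eps}B^{n+\eps}$.
\end{conj}

Earlier, Serre \cite{Se} had asked whether $\cN(X,B)\lesssim_X B^n(\log B)^{c}$ for some $c$. The exponent $n$ cannot be lowered, because $X$ may contain a rational linear space of dimension $n-1$. The logarithm is needed for the quadric $x_0x_1=x_2x_3$.

Conjecture \ref{HBConj} was proved by Heath-Brown \cite{HB} for $d=2$ and for $n\leq 2$, and by Browning, Heath-Brown and Salberger \cite{BHS} for $d\geq 6$. The case $n=3$ was completed in \cite{BH}. The global determinant method then gave the following result \cite{Sa2}.

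\begin{thm}[Salberger]
Conjecture \ref{HBConj} holds for $d\geq 4$. For $d=3$, it holds with a constant that depends on $X$.
\end{thm}

The factor $B^\eps$ was later removed for $d\geq 5$ \cite{CCDN}, and replaced by a power of $\log B$ for hypersurfaces of degree $d\geq 4$ \cite{BCK}. For cubics of arbitrary dimension, the best uniform bound that we know of is Salberger's $\cN(X,B)\lesssim_{m,\eps}B^{n+1/7+\eps}$ \cite{Sa1}. Our main result settles the remaining case of both Conjecture \ref{HBConj} and Serre's question.

\begin{thm}\label{mainThm}
Let $X\subset\PP^m(\CC)$ be irreducible, of dimension $n\geq 1$ and degree $d\geq 2$. Then for all $B\geq 2$,
$$
\cN(X,B)\lesssim_{d,m}B^n(\log B)^{(n+2)^2}.
$$
\end{thm}

Section \ref{mainProofSection} proves a version for forms with real coefficients and deduces Theorem \ref{mainThm} from it. The argument treats all degrees alike and does not use the results above.

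\begin{rem}
The power of $\log B$ has not been optimized, and we do not track the dependence on $d$. For $d\geq 4$, the bounds in \cite{CCDN,BCK} are better in these respects.
\end{rem}

\subsection{Progress on rational points near hypersurfaces}
Let $I\subset\RR^n$ be a cube, let $\phi\colon I\to\RR$, and let $0\leq\delta\leq 1$. Define
$$
\cN_\phi(I;B,\delta)=\#\big\{(q,a,b)\in\ZZ\times\ZZ^n\times\ZZ\colon 1\leq q\leq B,\ a/q\in I,\ |b-q\phi(a/q)|\leq\delta\big\}.
$$
Equidistribution would predict a count of size $\delta B^{n+1}$. After work on curves by Huxley \cite{Hx} and by Vaughan and Velani \cite{VV}, Huang \cite{Hu} proved the bound $O(\delta B^{n+1}+B^{n+\eps})$ when $\phi$ is sufficiently smooth and $\det D^2\phi$ never vanishes. He also pointed out the connection with dimension growth. Under weaker curvature hypotheses, bounds of this strength are known for restricted ranges of $\delta$ \cite{BY,SST}, and sharp counts are known for a class of homogeneous functions \cite{ST}. We show that one nonzero principal curvature and two derivatives are enough.

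\begin{thm}\label{C2Thm}
Let $\phi\in C^2([0,1]^n)$, and suppose that $D^2\phi(x)$ is a nonzero matrix for every $x$. Then for all $B\geq 2$ and $0\leq\delta\leq 1$,
$$
\cN_\phi([0,1]^n;B,\delta)\lesssim_\phi \delta B^{n+1}+B^n(\log B)^{(n+2)^2}.
$$
\end{thm}

Flat points contribute one further term.

\begin{thm}\label{analyticThm}
Let $k\geq 3$ and let $\phi$ be real analytic near $[0,1]^n$. Suppose that at each point of $[0,1]^n$, some partial derivative of $\phi$ of order between $2$ and $k$ is nonzero. Then for all $B\geq 2$ and $0\leq\delta\leq 1$,
$$
\cN_\phi([0,1]^n;B,\delta)\lesssim_{\phi,k} \delta B^{n+1}+\big(\delta^{1/k}B^{n+1-1/k}+B^n\big)(\log B)^{(n+2)^2}.
$$
\end{thm}

Both terms in the parentheses are needed: for $\phi(x)=x_1^k$, they are attained by the triples with $b=0$. This example also shows that the curvature hypothesis in Theorem \ref{C2Thm} cannot be dropped. Unlike Huang, we prove only upper bounds, not asymptotic formulas.

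\subsection{Proof sketch}
The plan of the proof comes from harmonic analysis. To count the directions of line segments near a low-degree hypersurface in $\RR^4$, Zahl \cite{Z} splits the hypersurface according to the size of its second fundamental form. The flat part lies near a few hyperplanes, and the count is made by covering with prisms and rescaling them to unit size. The sets in his decomposition are semi-algebraic of bounded complexity, so the constants depend only on the degree. This is the kind of uniformity that Conjecture \ref{HBConj} asks for. We follow the same plan, with lattice points in place of line segments.

Suppose first that $X$ is the graph of a function $\phi$ whose Hessian has size about $1$. Rational points of $X$ are lattice points on a cone in $\RR^{n+2}$. Up to height $B$, this cone is covered by $B^n$ prisms of dimensions $B\times 1\times\dots\times 1\times B^{-1}$. Each has volume about $1$, so we hope that it contains $O(1)$ lattice points on average. A prism can contain many more only if it has a large section by a rational subspace $V$.

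For a fixed $V$, the sum of these sections over all prisms is easy to estimate (Section \ref{prismSection}). Curvature is needed only when $V$ is a hyperplane, and one curved direction suffices. The difficulty is that $V$ depends on the prism. We arrange the prisms in a dyadic tree and observe that $V$ can change only where two consecutive successive minima are comparable. At such a place, the contribution of $V$ is controlled by subspaces of the two neighboring dimensions (Section \ref{minimaSection}). This mechanism is due to Eskin, Margulis and Mozes \cite{EMM}, who used it for quadratic forms. The translation of rational points near a manifold into lattice points in such prisms appears in \cite{BY}.

Now consider $\phi(x)=\sigma x_1^2$ with $\sigma$ tiny. After a vertical dilation this is the previous situation, but for a distorted lattice. Our estimate holds for every lattice, and it shows that a cube of side $r$ on which the Hessian has roughly constant nonzero size carries at most about $B^nr^{n-1}$ points, however small that size is (Section \ref{patchSection}). When $X$ is algebraic, $O(r^{1-n}\log B)$ cubes of each side $r$ suffice. On the cubes where the Hessian is smaller than about $B^{-n-2}$, the rational points lie in a single hyperplane, by the determinant argument of Bombieri and Pila \cite{BP}. Only at this last step do we use that $X$ is not linear.

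\section{A primer on tame sets and lattices}
From now on $N=n+2$, and all implicit constants may depend on $n$. We may and will assume that $B\geq2$ is a power of $2$. Cubes are closed and parallel to the axes, and $\cD_j$ is the set of dyadic subcubes of $[0,1]^n$ of side $2^{-j}$. For a subset of an $i$-dimensional subspace, $|\cdot|$ is $i$-dimensional Lebesgue measure.

\subsection{Tame sets}
The complexity of a semi-algebraic set is the least total degree of the polynomials in a description of it. By a \emph{tame family} we mean either the semi-algebraic subsets of $\RR^m$ of complexity at most $E$, or the fibers of one globally subanalytic set. The second kind is needed only for Theorem \ref{analyticThm}. The boundaries of the sets in a tame family belong to a tame family and have dimension less than $m$. See \cite{vdD} for background.

The following covering bound is standard; see \cite[Chapters 3 and 5]{YC}. For algebraic sets it follows from Wongkew's theorem \cite{Wo}.

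\begin{lem}\label{coveringLem}
Let $Y$ belong to a tame family and have dimension at most $e$. Let $I$ be a cube of side $r$ and let $0<\rho\leq r$. Then $Y\cap I$ can be covered by $O((r/\rho)^e)$ cubes of side $\rho$. The constant depends only on the family.
\end{lem}

A cube of side $1/B$ contains $a/q$ for only $O(B)$ integer pairs $(q,a)$ with $1\leq q\leq B$. This has two consequences for a cube $I$ of side $r\geq 1/B$. If $I\subset\RR^n$, then
\begin{equation}\label{trivialBound}
\cN_\phi(I;B,\delta)\lesssim B^{n+1}r^n
\end{equation}
for every $\phi$. If $I\subset\RR^{n+1}$, and $Y$ belongs to a tame family and has dimension at most $n-1$, then
\begin{equation}\label{lowDimBound}
\#\{(q,a)\in\ZZ\times\ZZ^{n+1}\colon 1\leq q\leq B,\ a/q\in Y\cap I\}\lesssim B^nr^{n-1}.
\end{equation}

\begin{lem}[Decomposition into cubes]\label{cubeLem}
Let $W\subset[0,1]^n$ belong to a tame family. Then $W$ is covered by a set $\cI(W)$ of dyadic cubes with disjoint interiors and sides in $[1/B,1]$, such that
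\begin{itemize}
\item $\cI(W)$ has $O(r^{1-n})$ cubes of each side $r$;
\item every cube of $\cI(W)$ with side greater than $1/B$ is contained in $W$.
\end{itemize}
\end{lem}
\begin{proof}
Take the maximal dyadic cubes of side greater than $1/B$ contained in $W$. Add the dyadic cubes of side $1/B$ that meet $W$ and do not lie in one of these. If a chosen cube has side $r<1$, then its parent meets $W$ without being contained in $W$, so the parent meets $\partial W$. Now apply Lemma \ref{coveringLem} to $\partial W$.
\end{proof}

\begin{lem}[Decomposition into graphs]\label{graphLem}
Let $Z\subset[0,1]^{n+1}$ be semi-algebraic, of dimension at most $n$ and complexity at most $E$. Then $Z$ is a union of $O_E(1)$ semi-algebraic sets of complexity $O_E(1)$. Each of them either has dimension at most $n-1$, or, after a permutation of the coordinates, is the graph of a $C^2$ function $\phi$ on an open set $U\subset[0,1]^n$ with $|\partial_i\phi|\leq 1$ for all $i$.
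\end{lem}
\begin{proof}
We use $C^2$ cell decomposition \cite[Chapters 3 and 7]{vdD}. Since it can be carried out with the coefficients as parameters, the number and complexity of the cells are bounded in terms of $E$.

Decompose $Z$ into $C^2$ cells. Split each $n$-dimensional cell according to the first index $j$ for which the $j$-th coordinate of its unit normal has the largest magnitude. Decompose the $j$-th piece again, taking the $j$-th coordinate last. A resulting $n$-dimensional cell is open in the original one, so its tangent spaces do not contain $e_j$. It is therefore a graph over an open set. The partial derivatives of the graphing function are, up to sign, the ratios of the other coordinates of the normal to the $j$-th.
\end{proof}

\subsection{Successive minima}
Let $\Lambda\subset\RR^N$ be a lattice and let $K$ be a symmetric convex body. Write $\lambda_1(K)\leq\dots\leq\lambda_N(K)$ for the successive minima of $K$ with respect to $\Lambda$, and define
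$$
\alpha_0(K)=1,\qquad \alpha_i(K)=\big(\lambda_1(K)\cdots\lambda_i(K)\big)^{-1}.
$$
For $0<i<N$ we have
\begin{equation}\label{logConcave}
\alpha_{i-1}(K)\,\alpha_{i+1}(K)=\frac{\lambda_i(K)}{\lambda_{i+1}(K)}\,\alpha_i(K)^2\leq\alpha_i(K)^2.
\end{equation}
We need two classical facts. If $V$ is spanned by lattice vectors that realize the first $i$ minima, then Minkowski's second theorem in $V$ gives
\begin{equation}\label{minkowski}
\alpha_i(K)\sim\frac{|K\cap V|}{\det(\Lambda\cap V)}.
\end{equation}
Second (see for example \cite{BHW}),
\begin{equation}\label{latticeCount}
\#(K\cap\Lambda)\sim\prod_{i=1}^N\max\big(1,\lambda_i(K)^{-1}\big)=\max_{0\leq i\leq N}\alpha_i(K).
\end{equation}
The constants in both depend only on $N$.

\section{Prisms along a curved graph}\label{prismSection}
This section builds a tree of prisms that follow the cone over a curved graph. Its main result, Lemma \ref{sectionLem}, bounds their sections by a fixed subspace.

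Let $\cE\subset\RR^n$ consist of the vectors $e_i$ and $e_i+e_j$ with $i<j$, and write $\partial_v=v\cdot\nabla$.

\begin{defn}
For $A\geq1$, let $\cF_A$ be the set of $\psi\in C^2([0,1]^n)$ such that $\psi(0)=0$, $\nabla\psi(0)=0$, $|\partial_i\partial_j\psi|\leq A$ for all $i,j$, and $|\partial_v^2\psi|\geq 1$ on $[0,1]^n$ for some $v\in\cE$.
\end{defn}

In Sections \ref{prismSection}--\ref{patchSection}, implicit constants may depend on $A$. Fix $\psi\in\cF_A$, and write points of $\RR^N$ as $(t,y,z)\in\RR\times\RR^n\times\RR$. For a dyadic cube $J=x_J+[0,\eta]^n$, define
\begin{align*}
g_J(t,y,z)&=\big(t,\ tx_J+\eta y,\ t\psi(x_J)+\eta\nabla\psi(x_J)\cdot y+\eta^2z\big),\\
\psi_J(y)&=\eta^{-2}\big(\psi(x_J+\eta y)-\psi(x_J)-\eta\nabla\psi(x_J)\cdot y\big).
\end{align*}
Let $R=[-1,1]^N$ and $R_J=g_J(R)$. Thus $R_{[0,1]^n}=R$ and $|R_J|=\eta^N|R|$. We will use three properties of these prisms.

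\begin{itemize}
\item[(P1)] We have $\psi_J\in\cF_A$. Moreover, $g_J$ maps the prism of $\psi_J$ over a cube $J'$ to the prism of $\psi$ over $x_J+\eta J'$. This follows by composing the two linear maps.
\item[(P2)] There is $c=c(n,A)\geq1$ such that $c^{-1}R_J\subset R_{J'}\subset cR_J$ whenever $J'$ is a child of $J$. By (P1) it suffices to check this for $J=[0,1]^n$, where $g_{J'}$ and its inverse have bounded entries.
\item[(P3)] If $x\in J$, $|t|\leq 1$ and $|z-t\psi(x)|\leq\eta^2$, then $(t,tx,z)$ lies in a bounded dilate of $R_J$. Indeed, if $x=x_J+\eta y$, then this point is $g_J(t,ty,t\psi_J(y)+z')$ with $|z'|\leq 1$.
\end{itemize}

\begin{lem}[Sections by a fixed subspace]\label{sectionLem}
Let $V\subset\RR^N$ be a linear subspace of dimension $i$, with $0<i<N$. Then for all $j\geq0$,
$$
\sum_{J\in\cD_j}|R_J\cap V|\lesssim (j+1)\,2^{j(n-i)}\,|R\cap V|.
$$
\end{lem}
\begin{proof}
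Let $\eta=2^{-j}$. Note that $|R\cap V|\sim 1$.

Suppose first that $i\leq n$. The projection of $V$ to the $(t,y)$ variables is a proper subspace of $\RR^{n+1}$, so some linear form $\ell(t,y)$ of norm one vanishes on $V$. Put $w_J=|\ell(1,x_J)|+\eta$. Every point of $R_J$ has the form $t(1,x_J,\psi(x_J))+O(\eta)$ with $|t|\leq 1$. If this point lies in $V$, then $|t|\lesssim\eta/w_J$. Since $w_J\lesssim 1$, the set $R_J\cap V$ lies in a box with one side $O(\eta/w_J)$ and all other sides $O(\eta)$. Hence $|R_J\cap V|\lesssim\eta^i/w_J$. The set of $x\in[0,1]^n$ with $|\ell(1,x)|\leq\rho$ has measure $O(\rho)$, so
$$
\sum_{J\in\cD_j}|R_J\cap V|\lesssim\eta^{i-n}\int_{[0,1]^n}\frac{dx}{|\ell(1,x)|+\eta}\lesssim(j+1)\eta^{i-n}.
$$

Now suppose that $i=n+1$, so that $V$ is the kernel of a linear form $\ell(t,y,z)=\ell_0t+\ell'\cdot y+\ell''z$ of norm one. Put $w_J=\max_{R_J}|\ell|$. The prism $R_J$ contains a cone with base $R_J\cap V$ and height $w_J$, so $|R_J\cap V|\lesssim\eta^{N}/w_J$. Let $u(x)=\ell(1,x,\psi(x))$. By (P3), and because $R_J$ contains a ball of radius $\gtrsim\eta^2$, we have $w_J\gtrsim|u(x)|+\eta^2$ for all $x\in J$. Therefore
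\begin{equation}\label{hyperplaneSum}
\sum_{J\in\cD_j}|R_J\cap V|\lesssim\eta^2\int_{[0,1]^n}\frac{dx}{|u(x)|+\eta^2}.
\end{equation}

We claim that $|\{|u|\leq\rho\}|\lesssim\rho^{1/2}$ for all $\rho>0$. Let $c_0>0$ be small in terms of $n$ and $A$. If $|\ell''|\geq c_0$, then $|\partial_v^2u|\geq c_0$ on the cube. On each line parallel to $v$, the set $\{|u|\leq\rho\}$ then has length $O(\rho^{1/2})$, and the claim follows. If $|\ell''|<c_0$, then $u$ is within $O(c_0)$ of $\ell_0+\ell'\cdot x$ in the $C^1$ norm. If some coordinate of $\ell'$ has magnitude at least $1/(10n)$, the corresponding partial derivative of $u$ has magnitude $\gtrsim1$ throughout the cube. Otherwise $|\ell_0|\geq1/2$ and $|u|\gtrsim 1$. The claim holds in both cases.

Summing over dyadic $\rho\geq\eta^2$, we see that the integral in \eqref{hyperplaneSum} is $O(\eta^{-1})$. The sum is thus $O(\eta)=O(\eta^{i-n})$.
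\end{proof}

\section{Successive minima on average}\label{minimaSection}
We next allow the subspace to vary with the prism. The following proposition is the heart of the paper. Its constant does not depend on the lattice.

\begin{prop}\label{keyProp}
Let $\psi\in\cF_A$ and let $\Lambda\subset\RR^N$ be any lattice. Then for all $j\geq 0$ and $0\leq i\leq N$,
$$
\sum_{J\in\cD_j}\alpha_i(R_J)\lesssim (j+1)^{2i(N-i)}\,2^{j(n-i)}\,\alpha_i(R).
$$
\end{prop}
\begin{proof}
Fix $j$, and define
$$
S_i(l)=2^{l(i-n)}\sum_{J\in\cD_l}\alpha_i(R_J),\qquad m_i=\max_{0\leq l\leq j}\frac{S_i(l)}{\alpha_i(R)}.
$$
Taking $l=0$ shows that $m_i\geq 1$. We have $m_0=1$, and $m_N\lesssim1$ by \eqref{minkowski}. We will prove that
\begin{equation}\label{convexity}
m_i\leq L\,(m_{i-1}m_{i+1})^{1/2}\quad\textrm{for }0<i<N,\qquad\textrm{where } L=O\big((j+1)^2\big).
\end{equation}
This says that $i\mapsto\log m_i-i(N-i)\log L$ is convex, so it is largest at $i=0$ or $i=N$. Hence $m_i\lesssim L^{i(N-i)}$, which is the proposition.

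Fix $0<i<N$, and let $c$ be the constant from (P2). Say that a dyadic cube $J$ has a \emph{gap} if $\lambda_{i+1}(R_J)>c^2\lambda_i(R_J)$. In that case let $V_J$ be the span of $\Lambda\cap\lambda_i(R_J)R_J$. It has dimension $i$.

\medskip\noindent{\bf 1. The subspace persists while there is a gap.} Suppose that $J$ and its child $J'$ both have a gap. By (P2), $\lambda_i(R_{J'})\leq c\lambda_i(R_J)$. A lattice vector outside $V_J$ has $R_J$-norm at least $\lambda_{i+1}(R_J)$. Its $R_{J'}$-norm is therefore at least
$$
c^{-1}\lambda_{i+1}(R_J)>c\lambda_i(R_J)\geq\lambda_i(R_{J'}).
$$
Thus $V_{J'}\subset V_J$, and the two spaces are equal.

\medskip\noindent{\bf 2. Tracing a gap back to its origin.} For each dyadic cube $J$ we define a cube $J^*\supset J$. If $J$ has no gap, let $J^*=J$. Otherwise let $J^*$ be the largest dyadic cube containing $J$ such that every dyadic cube between $J$ and $J^*$, both included, has a gap.

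If $J^*\neq[0,1]^n$, then $J^*$ or its parent has no gap. By (P2), $\lambda_{i+1}(R_{J^*})\leq c^4\lambda_i(R_{J^*})$, and \eqref{logConcave} gives
\begin{equation}\label{tie}
\alpha_i(R_{J^*})\lesssim\big(\alpha_{i-1}(R_{J^*})\,\alpha_{i+1}(R_{J^*})\big)^{1/2}.
\end{equation}

Now let $l'\leq l\leq j$ and $H\in\cD_{l'}$. We claim that
\begin{equation}\label{oneSubtree}
\sum_{J\in\cD_l,\ J^*=H}\alpha_i(R_J)\lesssim(j+1)\,2^{(l-l')(n-i)}\,\alpha_i(R_H).
\end{equation}
If $H$ has no gap, the only possible term is $J=H$. If $H$ has a gap, then $V_J=V_H$ for every term, by Step 1. By \eqref{minkowski},
$$
\frac{\alpha_i(R_J)}{\alpha_i(R_H)}\sim\frac{|R_J\cap V_H|}{|R_H\cap V_H|}.
$$
The last ratio is unchanged when we apply $g_H^{-1}$. In view of (P1), the bound \eqref{oneSubtree} follows from Lemma \ref{sectionLem} for the function $\psi_H$ and the subspace $g_H^{-1}V_H$.

\medskip\noindent{\bf 3. Summation.} Sum \eqref{oneSubtree} over $H$, and use \eqref{tie} for the cubes $H\neq[0,1]^n$ that occur. By the Cauchy--Schwarz inequality,
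$$
S_i(l)\lesssim(j+1)\Big(\alpha_i(R)+\sum_{l'=1}^{l}\big(S_{i-1}(l')\,S_{i+1}(l')\big)^{1/2}\Big).
$$
By \eqref{logConcave} for $R$, each term of the inner sum is at most $(m_{i-1}m_{i+1})^{1/2}\alpha_i(R)$. Since $m_{i-1},m_{i+1}\geq 1$, this proves \eqref{convexity}.
\end{proof}

\section{Counting on a curved patch}\label{patchSection}
We now convert Proposition \ref{keyProp} into a count of rational points over one cube. When $\delta=0$, the bound does not involve the size $\sigma$ of the curvature.

\begin{prop}\label{patchProp}
Let $I\subset\RR^n$ be a cube of side $r\in[1/B,1]$, let $\phi\in C^2(I)$, and let $0<\sigma\leq A/r$. Suppose that $|\partial_i\partial_j\phi|\leq A\sigma$ on $I$ for all $i,j$, and that $|\partial_v^2\phi|\geq\sigma$ on $I$ for some $v\in\cE$. Then for $0\leq\delta\leq1$,
\begin{equation}\label{patchBound}
\begin{split}
\cN_\phi(I;B,\delta)\lesssim{}&\delta B^{n+1}r^n+B^nr^{n-1}(\log B)^{N^2/2}\\
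&+B^{n+1}r^{n-1}\Big(\frac{\delta}{B\sigma}\Big)^{1/2}(\log B)^{2n+2}.
\end{split}
\end{equation}
\end{prop}
\begin{proof}
If $\delta>B\sigma r^2$, then \eqref{trivialBound} is bounded by the last term of \eqref{patchBound}. So assume that $\delta\leq B\sigma r^2$. Write $I=x_I+[0,r]^n$, and define
\begin{align*}
\psi(y)&=(\sigma r^2)^{-1}\big(\phi(x_I+ry)-\phi(x_I)-r\nabla\phi(x_I)\cdot y\big),\\
G(t,y,z)&=B\big(t,\ tx_I+ry,\ t\phi(x_I)+r\nabla\phi(x_I)\cdot y+\sigma r^2z\big).
\end{align*}
Then $\psi\in\cF_A$. We will work with the lattice $\Lambda=G^{-1}\ZZ^N$.

We first estimate $\alpha_i(R)$. If an integer point $(q,a,b)$ lies in $G\big((Br)^{-1}R\big)$, then $|q|\leq 1/r$, each coordinate of $a-qx_I$ has magnitude at most $1$, and $b$ is within $\sigma r\leq A$ of a number determined by $(q,a)$. There are $O(1/r)$ such points. Since $\alpha_i(sR)=s^i\alpha_i(R)$, it follows from \eqref{latticeCount} and \eqref{minkowski} that
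\begin{equation}\label{rootBounds}
\alpha_i(R)\lesssim B^ir^{i-1}\quad(0\leq i\leq N),\qquad \alpha_N(R)\sim\det G=B^N\sigma r^{n+2}.
\end{equation}

Let $\eta=2^{-j}\leq1$ be the smallest power of $2$ with
$$
\eta\geq\max\Big(\frac1{Br},\ \Big(\frac{\delta}{B\sigma r^2}\Big)^{1/2}\Big).
$$
Then $j+1\lesssim\log B$. Suppose that $(q,a,b)$ is counted by $\cN_\phi(I;B,\delta)$, and write $a/q=x_I+rx$ and $t=q/B$. Then $G^{-1}(q,a,b)=(t,tx,z)$, where
$$
|z-t\psi(x)|=\frac{|b-q\phi(a/q)|}{B\sigma r^2}\leq\eta^2.
$$
By (P3), this point lies in a bounded dilate of $R_J$ for some $J\in\cD_j$. By \eqref{latticeCount} and Proposition \ref{keyProp},
$$
\cN_\phi(I;B,\delta)\lesssim\sum_{i=0}^N\sum_{J\in\cD_j}\alpha_i(R_J)\lesssim\sum_{i=0}^N(\log B)^{2i(N-i)}\,\eta^{i-n}\alpha_i(R).
$$
Finally, \eqref{rootBounds} and the choice of $\eta$ give
\begin{align*}
\eta^{i-n}\alpha_i(R)&\lesssim(Br)^{n-i}B^ir^{i-1}=B^nr^{n-1}\qquad(i\leq n),\\
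\eta\,\alpha_{n+1}(R)&\lesssim B^nr^{n-1}+B^{n+1}r^{n-1}\big(\delta/(B\sigma)\big)^{1/2},\\
\eta^2\alpha_N(R)&\lesssim B^n\sigma r^n+\delta B^{n+1}r^n\lesssim B^nr^{n-1}+\delta B^{n+1}r^n.
\end{align*}
The exponent $2i(N-i)$ is always at most $N^2/2$. It equals $2n+2$ when $i=n+1$, and it vanishes when $i=N$. This proves \eqref{patchBound}.
\end{proof}

To apply the proposition, we sort points by the size of the Hessian.

\begin{defn}\label{levelSetDefn}
Let $\phi$ be a $C^2$ function on a set $U$. Define $M(x)=\max_{v\in\cE}|\partial_v^2\phi(x)|$. For $\sigma>0$ and $v\in\cE$, define
$$
W_{\sigma,v}=\{x\in U\colon \sigma\leq|\partial_v^2\phi(x)|=M(x)<2\sigma\}.
$$
\end{defn}
By polarization, $|\partial_i\partial_j\phi|\leq\frac32M$. Thus the derivative bounds in Proposition \ref{patchProp} hold, for any $A\geq3$, on every cube contained in $W_{\sigma,v}$.

\section{Proof of Theorem \ref{mainThm}}\label{mainProofSection}
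We begin with hypersurfaces, for which we can allow arbitrary real coefficients.

\begin{techThm}
Let $F\in\RR[x_0,\ldots,x_{n+1}]$ be a form of degree at most $D$ that does not vanish identically on any rational hyperplane. Then for all $B\geq2$,
$$
\#\{x\in\ZZ^{n+2}\colon |x|_\infty\leq B,\ F(x)=0\}\lesssim_D B^n(\log B)^{(n+2)^2}.
$$
\end{techThm}
\begin{proof}
Implicit constants in this proof depend only on $n$ and $D$. The hypothesis is preserved by permutations and sign changes of the variables. It therefore suffices to count the integer points $(q,p)$ with $1\leq q\leq B$ and $p/q\in Z$, where
$$
Z=\{u\in[0,1]^{n+1}\colon F(1,u)=0\}.
$$
The set $Z$ has dimension at most $n$. Its intersection with any rational affine hyperplane has dimension at most $n-1$.

Apply Lemma \ref{graphLem}. By \eqref{lowDimBound}, the pieces of dimension at most $n-1$ contribute $O(B^n)$. It remains to count the triples $(q,a,b)$ with $1\leq q\leq B$, $a/q\in U$ and $b=q\phi(a/q)$, for one of the graphs $\phi\colon U\to[0,1]$.

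Let $c_1>0$ be a small constant depending on $n$, and let $\sigma_0$ be the largest power of $2$ not exceeding $c_1B^{-N}$. In the notation of Definition \ref{levelSetDefn}, the set $U$ is the union of the following $O(\log B)$ sets:
\begin{itemize}
\item the sets $W_{\sigma,v}$, where $v\in\cE$ and $\sigma\in[\sigma_0,2B]$ is a power of $2$;
\item the sets $W_{\infty,v}=\{x\in U\colon|\partial_v^2\phi(x)|\geq 4B\}$, where $v\in\cE$;
\item the set $W_0=\{x\in U\colon M(x)<\sigma_0\}$.
\end{itemize}
Each of these sets $W$ is semi-algebraic of complexity $O(1)$, so Lemma \ref{cubeLem} applies to it. We claim that for every $I\in\cI(W)$ of side $r$, the number of triples with $a/q\in I$ is
\begin{equation}\label{perCube}
O\big(B^nr^{n-1}(\log B)^{N^2/2}\big).
\end{equation}
If $r=1/B$, there are $O(B)$ triples and the claim holds. So suppose that $r>1/B$, in which case $I\subset W$.

\medskip\noindent{\bf 1. Curved cubes.} Suppose that $|\partial_v^2\phi|\geq\sigma$ on $I$. The cube contains a segment $\{x+sv\colon0\leq s\leq r\}$, along which $\partial_v\phi$ changes by at least $\sigma r$. Since $|\partial_v\phi|\leq2$, we get $\sigma r\leq 4$. This rules out $W=W_{\infty,v}$. If $W=W_{\sigma,v}$, it shows that Proposition \ref{patchProp} applies with $A=4$ and $\delta=0$, which gives \eqref{perCube}.

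\medskip\noindent{\bf 2. Flat cubes.} Suppose that $W=W_0$. On $I$, the function $\phi$ differs from an affine function by $O(\sigma_0)$. For each of our triples, $b$ therefore differs from a fixed real linear form in $(q,a)$ by $O(B\sigma_0)$. After a column operation, we see that the determinant of any $N$ of the triples is $O(B^{n+2}\sigma_0)=O(c_1)$. It is an integer, so it vanishes if $c_1$ is small enough.

Hence all the triples lie in one rational hyperplane of $\RR^N$, and the points $(a,b)/q$ lie in one rational affine hyperplane $H$. They also lie in a cube of side $O(r)$, because $|\partial_i\phi|\leq1$. The set $Z\cap H$ has bounded complexity and dimension at most $n-1$. So \eqref{lowDimBound} gives \eqref{perCube}.

\medskip\noindent{\bf 3. Summation.} There are $O(\log B)$ sets $W$ and $O(\log B)$ sides $r$. For each pair there are $O(r^{1-n})$ cubes. The total is $O\big(B^n(\log B)^{N^2/2+2}\big)$, and $N^2/2+2\leq N^2$.
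\end{proof}

The reduction to hypersurfaces is a standard projection argument (compare \cite{BHS}). We include it, since we need only a simple form of it.

\begin{proof}[Proof of Theorem \ref{mainThm}]
We use induction on $m\geq n+1$. If $m=n+1$, then $X$ is the zero set of an irreducible complex form $f$ of degree $d\geq2$. The real form $F=f\bar f$ has degree $2d$ and has no linear factor, so the technical version applies.

Suppose that $m\geq n+2$. Let $X'$ be the linear span of $X$ if this span has dimension $n+1$, and let $X'=X$ otherwise. Then $X'$ is a proper subvariety of degree at most $d$, so it lies in the zero set of a nonzero form $g$ of degree at most $d$. Choose $p\in\{0,\ldots,d\}^{m+1}$ with $g(p)\neq0$. After permuting coordinates, assume that $p_m\neq0$. Projection from $p$ is given by
$$
\pi(x)=(p_mx_i-p_ix_m)_{0\leq i<m}.
$$
A line through $p$ contains at most $d$ zeros of $g$, so $\pi$ is at most $d$-to-one on $X$. The image $\pi(X)\subset\PP^{m-1}(\CC)$ is irreducible, of dimension $n$ and degree at most $d$.

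If $\pi(X)$ were linear, then $X$ and $p$ would lie in a common linear space of dimension $n+1$. Since $X$ is not linear, this space would be $X'$, which contradicts $g(p)\neq0$. So $\pi(X)$ has degree at least $2$. Since $\cN(X,B)\leq d\,\cN(\pi(X),2dB)$, the induction closes.
\end{proof}

\section{Rational points near hypersurfaces}
We finish by proving Theorems \ref{C2Thm} and \ref{analyticThm}. Implicit constants may now depend on $\phi$ and $k$.

\begin{proof}[Proof of Theorem \ref{C2Thm}]
The function $M$ is continuous and positive on $[0,1]^n$. By uniform continuity, we can divide $[0,1]^n$ into $O(1)$ cubes of side $r\sim1$ that satisfy the hypotheses of Proposition \ref{patchProp} with $\sigma\sim 1$ and $A\lesssim1$. We may assume that $B\geq1/r$. The last term of \eqref{patchBound} is then at most a constant times
$$
\delta^{1/2}B^{n+1/2}(\log B)^{2n+2}\leq\delta B^{n+1}+B^n(\log B)^{4n+4}.
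$$
Since $4n+4\leq N^2$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{analyticThm}]
Let $\rho=\max\big((\delta/B)^{1/k},1/B\big)$, and let $\sigma_0$ be the smallest power of $2$ that is at least $\rho^{k-2}$. The cube $U=[0,1]^n$ is covered by $W_0=\{M<\sigma_0\}$ together with $O(\log B)$ sets $W_{\sigma,v}$, where $\sigma$ is a power of $2$ and $\sigma_0\leq\sigma\lesssim1$. These sets belong to a tame family that depends only on $\phi$. Apply Lemma \ref{cubeLem} to each of them. The cubes of side $1/B$ contribute $O(B^n\log B)$ in total.

Near each point of $U$, some second partial derivative of $\phi$ has a nonvanishing directional derivative of order at most $k-2$. By compactness and van der Corput's sublevel set estimate \cite{CCW},
$$
|W_0|\lesssim\sigma_0^{1/(k-2)}\lesssim\rho.
$$
By \eqref{trivialBound}, the larger cubes of $\cI(W_0)$ contribute $O(B^{n+1}\rho)$.

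Apply Proposition \ref{patchProp} to each remaining cube. These cubes have total volume $O(1)$, so the first terms of \eqref{patchBound} sum to $O(\delta B^{n+1})$. The quantities $r^{n-1}$ sum to $O((\log B)^2)$, and
$$
\Big(\frac{\delta}{B\sigma}\Big)^{1/2}\leq\rho^{k/2}\rho^{-(k-2)/2}=\rho.
$$
Altogether,
$$
\cN_\phi([0,1]^n;B,\delta)\lesssim\delta B^{n+1}+B^n(\log B)^{N^2/2+2}+B^{n+1}\rho\,(\log B)^{2n+4}.
$$
Both powers of $\log B$ are at most $N^2$, and $B^{n+1}\rho\leq\delta^{1/k}B^{n+1-1/k}+B^n$.
\end{proof}

\end{document}
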